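\documentclass[11pt,oneside,reqno]{amsart}
\usepackage{geometry,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\sh}{\mathsf s}
\newcommand{\ch}{\mathsf c}
\newcommand{\TT}{\mathsf T}
\newcommand{\HH}{\mathsf H}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\rev}{\mathrm{rev}}
\newcommand{\dir}{\mathrm{dir}}

\begin{document}
\title[From Metastability to Stability]{From Metastability to Stability:
Non-reversible, Two-dimensional Ising Dynamics at All Subcritical Temperatures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We add to the Metropolis--Hastings dynamics of the two-dimensional Ising model
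an arbitrarily small multiple of the directed dynamics of K\"unsch and
Godr\`eche--Bray. The added part is non-reversible but preserves the Gibbs
measures. We obtain two results, valid at every temperature below the critical
one. First, metastability turns into stability: both phases persist forever
under every sufficiently small perturbation of the rates, including a magnetic
field. On a torus, the transition time between the ground states is at least
exponential in the side length. Stability fails for the reversible dynamics,
and it fails at and above the critical temperature. Second, we compute exactly
the velocities of horizontal, vertical and diagonal interfaces, by showing that
the directed dynamics moves a quantum spin chain through a commuting transfer
matrix. As a consequence, droplets vanish in linear time and the pure phases
are reached exponentially fast from the ground states.
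\end{abstract}

\maketitle

\section{Introduction}

When a cold ferromagnet is exposed to a weak magnetic field, the phase opposite
to the field survives for a long time and then decays. The mathematical theory
of this phenomenon \cite{BdH,OV} was built for reversible dynamics. Kim and Seo
\cite{KS} proved Eyring--Kramers laws for several non-reversible Ising and Potts
dynamics that preserve the Gibbs measure, and compared them with their
reversible counterparts. On a fixed lattice and at vanishing temperature, they
found the same picture with different constants.

This article studies the effect of non-reversibility at a \emph{fixed
temperature} and in large or infinite volume. There the picture itself changes.
An arbitrarily weak non-reversible drive, which leaves the equilibrium states
untouched, prevents the metastable phase from ever decaying in a small field.

\subsection{Metastability with and without reversibility}

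\subsubsection*{Reversible dynamics}
In a field $h>0$ the Ising model has a unique Gibbs measure, and the usual
reversible dynamics converge to it. Schonmann and Shlosman \cite{SS} proved, in
two dimensions and at every subcritical temperature, that the minus phase decays
after a time $\exp\{(\lambda_c+o(1))/h\}$; see also \cite{GMV}. At zero field a
droplet of linear size $R$ is expected to vanish in a time of order $R^2$, and
relaxation inside a pure phase is no faster than a stretched exponential
\cite{BM}. Upper bounds on the mixing time with plus boundary conditions were
quasi-polynomial \cite{LMST} until the recent polynomial bound of \cite{GG}.

\subsubsection*{Non-reversible dynamics}
Two lines of work are relevant. The first concerns dynamics that keep the Gibbs
measure. K\"unsch \cite{Ku} found such a dynamics in which each spin sees only
its northern and eastern neighbors. It was studied further in \cite{GB,GP} and
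in \cite[Section 5.2]{KS}.

The second began with Toom \cite{To}, who proved that monotone cellular automata
which erode finite droplets remain non-ergodic under arbitrary small noise.
Bennett and Grinstein \cite{BG} explained this through direction-dependent
interface velocities, and argued that irreversibility can make phase coexistence
generic. Gray \cite{Gr} treated continuous time; see \cite{SST} for recent
developments. These theorems perturb a noiseless rule. They apply to the purely
directed dynamics at very low temperature, where it is a noisy version of Toom's
north-east-center rule. They do not reach the critical point, and they do not
apply to a reversible dynamics with a weak drive.

\subsubsection*{Main contribution}
We prove Toom stability for every positive strength of the drive and every
subcritical temperature (Theorem \ref{t:stab}), and neither condition can be
dropped (Remark \ref{r:sharp}). This establishes the scenario of \cite{BG} in
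the whole ordered phase of the Ising model. The result rests on exact formulas
for interface velocities (Theorem \ref{t:vel}). We are not aware of an earlier
rigorous computation of such a velocity for a kinetic Ising model at a fixed
positive temperature.

\subsection{New strategy}

\subsubsection*{Difficulty of the problem}
There is no small parameter at the microscopic scale, and the stationary
measures of a perturbed dynamics are unknown. Thus neither contour expansions
nor potential theory apply directly. We instead create a small parameter at a
large scale. This requires two facts about the unperturbed dynamics: droplets
are eroded at a positive speed, and the bulk quickly forgets its initial state.

\subsubsection*{Interface velocity via commuting operators}
On a cylinder, the directed dynamics preserves the Gibbs structure and changes
only the boundary vectors, which evolve under a quantum spin chain commuting
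with the transfer matrix. The interface velocity is then the ratio of two
exponentially small eigenvalue splittings. The commutation relations are
classical \cite{Su,SM,Ba}. Building a dynamics from them is in the spirit of the
intertwinings of \cite{DF,BF}, and a related drift is computed for track
exchanges in \cite{DKKMO}.

\subsubsection*{Relaxation via relative entropy}
Finite-volume comparison arguments lose the invariant measure when the dynamics
is not reversible. We use instead the entropy method of Holley \cite{Ho} and
K\"unsch \cite{Ku}, and make it quantitative by an exploration argument.

\section{Models}

\subsection{Ising model}

\subsubsection*{Spin configurations and Gibbs measures}
Configurations $\sigma\in\{-1,+1\}^{\Z^2}$ are ordered coordinatewise. The two
constant configurations are $\boxplus$ and $\boxminus$, and $\sigma^x$ is
$\sigma$ flipped at $x$. Let $B_\ell=[-\ell,\ell]^2\cap\Z^2$. The Gibbs weight
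is $\exp(\beta\sum_{x\sim y}\sigma_x\sigma_y)$, so the inverse temperature of
\cite{KS} is $2\beta$. Write
\[
\sh=\sinh2\beta\;,\qquad\ch=\cosh2\beta\;.
\]
We assume $\beta>\beta_c$, that is, $\sh>1$. The pure phases are $\mu^\pm$, and
$m=\mu^+(\sigma_0)>0$. The Gibbs measure in $A$ with boundary condition $\xi$ is
$\mu_A^\xi$. The letters $c,C$ denote positive constants that may depend on
$\beta$ and on the unperturbed rates.

\subsubsection*{Equilibrium estimates}
Besides the FKG and Griffiths inequalities, we use the following known facts.
\begin{enumerate}[label=(I\arabic*),leftmargin=*]
\item \cite{CCS} Under $\mu^+$, the origin is joined to distance $\ell$ by a
$*$-connected path of minus spins with probability at most $Ce^{-c\ell}$. In
particular, truncated correlations decay exponentially and
$\mu^+_{B_\ell}(\sigma_0)\le m+Ce^{-c\ell}$.
\item \cite{MW,PV2} The two-point function at the dual temperature satisfies
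$\langle\sigma_0\sigma_z\rangle\le e^{-\tau(z)}$, where $\tau$ is a strictly
convex norm with $\cosh\tau(e_1)=\ch^2/\sh-1$ and $\tau(e_1-e_2)=2\log\sh$.
\item \cite{LMST} In $[-\ell,\ell]\times[0,2\ell]$, with minus boundary
condition on the bottom side and plus elsewhere, the probability that a minus
path joins the bottom to height $\delta\ell$ tends to $0$ as $\ell\to\infty$,
for every $\delta>0$.
\end{enumerate}
Every box has either a horizontal plus crossing or a vertical minus
$*$-crossing. Hence, if the law of $\sigma$ dominates $\mu^+$ and the law of
$\sigma'$ is dominated by $\mu^-$, then (I1) gives, under any coupling,
\begin{equation}\label{e:differ}
\PP[\sigma=\sigma'\text{ on a given box of side }\ell]\le Ce^{-c\ell}\;.
\end{equation}

\subsubsection*{Exploration of a box}
To \emph{explore} a box $B$, reveal the spins on its inner boundary, and keep
revealing the neighbors in $B$ of every revealed minus spin. The set
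$\mathcal A$ of unrevealed sites is increasing in $\sigma$, it is surrounded by
plus spins, and the event $\{\mathcal A=A\}$ depends only on the spins in
$B\setminus A$. Thus, under any measure satisfying the DLR equations in $B$, the
conditional law on $\mathcal A$ is $\mu^+_{\mathcal A}$, which dominates $\mu^+$.

\subsection{Reversible, directed and driven dynamics}

\subsubsection*{Rates}
Let $r^\rev(x,\sigma)\ge0$ be translation-invariant flip rates that depend on
the spins at $x$ and its four neighbors. We assume that they are attractive,
invariant under the global spin flip, and satisfy detailed balance. Examples are
the Metropolis--Hastings rates, the heat-bath rates, and $r^\rev\equiv0$. The
\emph{directed rates} and their adjoint are
\[
r^\dir(x,\sigma)=e^{-2\beta\sigma_x(\sigma_{x+e_1}+\sigma_{x+e_2})}\;,\qquad
r^*(x,\sigma)=e^{-2\beta\sigma_x(\sigma_{x-e_1}+\sigma_{x-e_2})}\;.
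\]
The former is the case $p=1$ of \cite[Section 5.2]{KS}. For $\kappa>0$, the
\emph{driven dynamics} has the attractive rates
\[
r_\kappa=r^\rev+\kappa\,r^\dir\;.
\]

\begin{prop}[\cite{Ku}]\label{p:inv}
The driven dynamics preserves $\mu^\pm$ and the Ising measure on every torus.
\end{prop}

\begin{proof}
The Gibbs weight satisfies
$\mu(\sigma^x)r^\dir(x,\sigma^x)=\mu(\sigma)r^*(x,\sigma)$. Moreover,
\begin{equation}\label{e:expand}
r^\dir(x,\sigma)=\ch^2-\ch\sh\,\sigma_x(\sigma_{x+e_1}+\sigma_{x+e_2})
+\sh^2\sigma_{x+e_1}\sigma_{x+e_2}\;,
\end{equation}
and similarly for $r^*$. So $\sum_x(r^*-r^\dir)$ telescopes, and it vanishes on a
torus. For a local function $f$, the $\mu^+$-mean of the generator applied to $f$
is $\kappa$ times the covariance of $f$ with $\sum_{x\in B_n}(r^*-r^\dir)$. This
sum consists of $O(n)$ boundary terms, so the covariance tends to $0$ by (I1).
\end{proof}

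\subsubsection*{Graphical construction}
Let $r^\pm$ be the rate at which a spin becomes $\pm1$, as a function of its
neighbors, and let $\Gamma=2\max r_\kappa+2$. Each site carries a Poisson process
of \emph{marks} of rate $\Gamma$, with independent uniform labels
$U\in[0,\Gamma]$. At a mark, the spin becomes $+1$ if $U\le r^+$, becomes $-1$ if
$U\ge\Gamma-r^-$, and is otherwise kept. This defines a monotone random flow
$\Phi_{s,t}$. We write
\[
\sigma^+_t=\Phi_{0,t}(\boxplus)\;,\qquad\sigma^-_t=\Phi_{0,t}(\boxminus)\;,\qquad
\psi(t)=\EE\,\sigma^+_t(0)-m\;.
\]
By Proposition \ref{p:inv}, the law of $\sigma_t^+$ dominates $\mu^+$, and $\psi$
is non-negative and non-increasing.

An \emph{influence path} runs backward in time and may jump to a neighboring site
at each mark it meets. With $v=4e^2\Gamma$, counting paths shows that for
$k\ge vs$,
\begin{equation}\label{e:speed}
\PP[\text{some influence path from $(x,t)$ makes $k$ jumps during }[t-s,t]]
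\le\frac{(4\Gamma s)^k}{k!}\le e^{-k}\;.
\end{equation}

\subsubsection*{Perturbations}
For $\epsilon\le1$, an \emph{$\epsilon$-perturbation} is a spin-flip dynamics
with finite-range rates $\widetilde r\ge0$ such that
$|\widetilde r-r_\kappa|\le\epsilon$. It need not be attractive, symmetric or
translation invariant. We build it from the same marks. It follows the
unperturbed update rule unless $U$ is within $\epsilon$ of a possible value of
$r^+$ or of $\Gamma-r^-$. Such marks are called \emph{exceptional}; their rate is
at most $64\epsilon$ per site.

\section{Main Results}

Throughout, $\beta>\beta_c$ and $\kappa>0$ are fixed and arbitrary.

\subsection{Stability of the phases}

Let $\mathcal T_\boxminus$ denote the hitting time of $\boxminus$.

\begin{thm}[Stability]\label{t:stab}
The following statements hold, also with the signs exchanged.
\begin{enumerate}
\item For all $\delta,\ell>0$ there exist $\epsilon,t_0>0$ with the following
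property. For every $\epsilon$-perturbation started from $\boxplus$, all
$t\ge t_0$ and all $x\in\Z^2$, the law of $\sigma_t$ on $x+B_\ell$ is within
total variation distance $\delta$ of $\mu^+$.
\item There exist $\epsilon,c>0$ such that, for large $L$, every
$\epsilon$-perturbation on the torus of side $L$ satisfies
\[
\PP_\boxplus[\mathcal T_\boxminus\le e^{cL}]\le e^{-cL}\;.
\]
\end{enumerate}
\end{thm}

In particular, for small $|h|$ the dynamics with rates
$r_\kappa(x,\sigma)e^{-h\sigma_x}$ has at least two stationary measures, and the
phase opposite to the field has an infinite lifetime.

\begin{rem}[Sharpness]\label{r:sharp}
If $\beta\le\beta_c$, the driven dynamics is ergodic. Indeed, its two extremal
stationary measures are translation invariant, hence Gibbs by \cite{Ku}, and
hence equal. If $\kappa=0$ and $r^\rev>0$, the same argument shows that the
dynamics is ergodic in every field $h\ne0$.
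\end{rem}

\subsection{Interface velocity}

Define
\[
w(e_1)=w(e_2)=-2\kappa\sinh2\beta\;,\qquad w(e_1+e_2)=-2\kappa\cosh^22\beta\;.
\]

\begin{thm}[Interface velocity]\label{t:vel}
Let $n\in\{e_1,e_2,e_1+e_2\}$, and let $\zeta$ be plus on $\{n\cdot x\le0\}$ and
minus elsewhere. For all $A,\epsilon>0$, with probability tending to $1$ as
$t\to\infty$, every $x\in B_{At}$ satisfies
\[
\Phi_{0,t}(\zeta)(x)=\begin{cases}
\sigma_t^+(x)&\text{if }n\cdot x\le(w(n)-\epsilon)t\;,\\
\sigma_t^-(x)&\text{if }n\cdot x\ge(w(n)+\epsilon)t\;.
\end{cases}
\]
\end{thm}

The velocities do not depend on $r^\rev$. They are not those of a uniform drift,
since
\begin{equation}\label{e:alpha}
\alpha:=w(e_1)+w(e_2)-w(e_1+e_2)=2\kappa(\sinh2\beta-1)^2>0\;.
\end{equation}
This quantity vanishes exactly at the critical point.

\subsection{Relaxation}

\begin{thm}[Fast relaxation]\label{t:relax}
\leavevmode
\begin{enumerate}
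\item Let $\xi$ be plus outside the triangle $\{x_1,x_2\ge0,\ x_1+x_2\le R\}$,
and let $t=(1+\epsilon)R/\alpha$ with $\epsilon>0$. With probability tending to
$1$ as $R\to\infty$, we have $\Phi_{0,t}(\xi)=\sigma_t^+$ on all of $\Z^2$.
\item We have $\psi(t)\le Ce^{-ct}$ for all $t\ge0$.
\end{enumerate}
\end{thm}

Part (2) is false for the reversible dynamics \cite{BM}. Thus the acceleration by
non-reversibility noted in \cite[Section 5.1]{KS} here changes the decay law.

\subsection{Comments on proof}

The first step is a weak form of Theorem \ref{t:relax}-(2).

\begin{prop}\label{p:poly}
For every $k$, we have $\psi(t)=O(t^{-k})$.
\end{prop}

Section \ref{s:strategy} derives Theorems \ref{t:stab} and \ref{t:relax} from
this proposition and Theorem \ref{t:vel}. The proposition is proved in Section
\ref{s:entropy}, and Theorem \ref{t:vel} in Sections \ref{s:transfer} and
\ref{s:velocity}. Three auxiliary lemmas are proved in the appendices.

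Our argument is specific to the planar Ising model. It determines the velocity
only in the directions stated above, and it gives no explicit bound on the
admissible size of the perturbation.

\section{General Strategy Based on Erosion}\label{s:strategy}

In this section we assume Theorem \ref{t:vel} and Proposition \ref{p:poly}.

\subsection{Erosion of droplets}

Put $n_1=-e_1$, $n_2=-e_2$, $n_3=e_1+e_2$, and $w_1=w_2=2\kappa\sh$,
$w_3=-2\kappa\ch^2$. Then
\[
n_1+n_2+n_3=0\;,\qquad w_1+w_2+w_3=-\alpha\;.
\]
Let $\zeta$ be plus on $\{n_i\cdot x\ge q\}$, where $|q|\le At$. Theorem
\ref{t:vel}, monotonicity and spin-flip symmetry give, uniformly in $q$ and
$\zeta$,
\begin{equation}\label{e:half}
\PP\big[\Phi_{0,t}(\zeta)=\sigma_t^+\text{ on }
\{x\in B_{At}:n_i\cdot x\ge q+(w_i+\epsilon')t\}\big]\longrightarrow1
\qquad(\epsilon'>0)\;.
\end{equation}

\begin{proof}[Proof of Theorem \ref{t:relax}-(1)]
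For large $A$, sites outside $B_{At}$ are handled by \eqref{e:speed}. Inside,
apply \eqref{e:half} with $q=1,1,R+1$ for $i=1,2,3$. A site in none of the three
resulting half-planes would satisfy
$0=\sum_in_i\cdot x<R+3-(\alpha-3\epsilon')t$. This is impossible for small
$\epsilon'$ and large $R$.
\end{proof}

\subsection{Block construction}

Let $\sigma_t$ be an $\epsilon$-perturbation started from $\boxplus$. For a small
constant $\theta$ and a large time $T$, set
\[
b=\lceil\theta T\rceil\;,\qquad s=b/v\;,\qquad R=\lceil v/\theta\rceil+2\;.
\]
We fix $\theta$ so that, for large $T$, we have $s\le T$ and
\begin{equation}\label{e:theta}
3b+(|w_i|+\alpha)s\le\alpha T/16\;.
\end{equation}
Note that $R$ does not depend on $T$. Let $T_j=T_0+jT$ with $T_0\in(-T,0]$, and
define
\[
Q_z=bz+[0,b)^2\;,\qquad W_z=\bigcup_{|z'-z|_\infty\le R}Q_{z'}\;,\qquad
\widehat\sigma_j=\Phi_{T_j-s,T_j}(\boxplus)\;.
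\]
We will compare $\sigma_{T_j}$ with the locally determined configuration
$\widehat\sigma_j$.

\begin{defn}[Errors]
A \emph{block} $(z,j)$ with $j\ge1$ is an \emph{error} unless all of the
following hold.
\begin{enumerate}[label=(E\arabic*),leftmargin=*]
\item Influence paths from $Q_z\times\{T_j\}$ make fewer than $vT$ jumps during
$[T_{j-1},T_j]$. Those from $W_z\times\{T_{j-1}\}$ make fewer than $b$ jumps
during $[T_{j-1}-s,T_{j-1}]$.
\item There is no exceptional mark within distance $b$ of $W_z$ during
$[T_{j-1}-s,T_j]$.
\item For $i=1,2,3$, we have $\zeta^i_{T_j}=\widehat\sigma_j$ on $Q_z$. Here
$\zeta^i$ is the unperturbed process started at time $T_{j-1}-s$ from the
configuration that is plus exactly on
$\{n_i\cdot(x-bz)\ge-(w_i+\alpha/8)T\}$.
\item The configurations $\Phi_{T_{j-1},T_j}(\boxminus)$ and $\widehat\sigma_j$
differ somewhere on $Q_z$.
\end{enumerate}
\end{defn}

Because of (E1), whether a block is an error depends only on the marks in the
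region described in (E2).

\begin{lem}\label{l:rare}
The probability $p$ that a block is an error tends to $0$ as $T\to\infty$ and
then $\epsilon\to0$.
\end{lem}

\begin{proof}
Use \eqref{e:speed} for (E1) and \eqref{e:differ} for (E4); (E2) is clear. For
(E3), apply \eqref{e:half} with time $T+s$ and $\epsilon'=\alpha/16$. By
\eqref{e:theta}, with high probability
$\zeta^i_{T_j}=\Phi_{T_{j-1}-s,T_j}(\boxplus)$ on $Q_z$. The latter configuration
lies below $\widehat\sigma_j$, and differs from it on $Q_z$ with probability at
most $b^2\psi(s)$. This tends to $0$ by Proposition \ref{p:poly}.
\end{proof}

Define the non-empty sets
\[
N_i=\{z\in\Z^2:|z|_\infty\le R,\ b\,n_i\cdot z\ge-(w_i+\alpha/4)T\}\;.
\]
By \eqref{e:theta},
\begin{equation}\label{e:gain}
\sum_in_i\cdot z_i\ge\frac{\alpha T}{4b}\ge1\qquad\text{whenever }z_i\in N_i\;.
\end{equation}

\begin{defn}[Bad blocks]
No block $(z,0)$ is bad. A block $(z,j)$ with $j\ge1$ is \emph{bad} if it is an
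error, or if each of the three sets $(z+N_i)\times\{j-1\}$ contains a bad block.
\end{defn}

\begin{lem}\label{l:dom}
If $j\ge1$ and $(z,j)$ is not bad, then $\sigma_{T_j}\ge\widehat\sigma_j$ on
$Q_z$, with equality if $T_j\ge s$.
\end{lem}

\begin{proof}
The reverse inequality for $T_j\ge s$ follows from (E1) and (E2). By (E3), it
remains to show that $\sigma_{T_j}\ge\zeta^i_{T_j}$ on $Q_z$ for some $i$. For
$j=1$ this follows from $\sigma_0=\boxplus$, (E1) and (E2).

For $j\ge2$, choose $i$ such that $(z+N_i)\times\{j-1\}$ has no bad block. On the
corresponding squares, induction gives
$\sigma_{T_{j-1}}\ge\widehat\sigma_{j-1}\ge\zeta^i_{T_{j-1}}$. By
\eqref{e:theta}, the other squares of $W_z$ are at distance at least $b$ from the
half-plane in (E3). There, (E1) and (E2) give
\[
\zeta^i_{T_{j-1}}=\Phi_{T_{j-1}-s,T_{j-1}}(\boxminus)\le\sigma_{T_{j-1}}\;.
\]
So $\sigma_{T_{j-1}}\ge\zeta^i_{T_{j-1}}$ on $W_z$, and (E1), (E2) carry this
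inequality to $Q_z$ at time $T_j$.
\end{proof}

A \emph{walk} is a finite sequence of blocks in which consecutive terms differ by
at most $2R$ in each space coordinate and by at most $1$ in time. Put $M=36R+2$.
A walk with $k$ terms is \emph{dense} if it visits at least $k/M$ distinct
errors. The following deterministic lemma is a form of Toom's argument; it is
proved in Appendix \ref{a:toom}.

\begin{lem}\label{l:toom}
Every bad block $(z,j)$ is the first term of a dense walk that stays at times at
most $j$.
\end{lem}

There are at most $C_R^k$ walks with $k$ terms from a given block, together with
a choice of some of their terms. Among any $f$ distinct blocks, at least $f/C_R$
are errors or not independently of each other. Therefore
\begin{equation}\label{e:peierls}
\PP[\text{a given block starts a walk with $k$ terms and at least $k/2M$ distinct
errors}]\le q^k\;,
\end{equation}
where $q=C_R\,p^{1/(2MC_R)}$. By Lemma \ref{l:rare}, $q$ can be made as small as
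we wish.

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{t:stab}-(1)]
Place the grids so that $t=T_j\ge s$ and $x+B_\ell\subset Q_z$. By Lemma
\ref{l:toom} and \eqref{e:peierls}, the block $(z,j)$ is bad with probability at
most $2q$. Otherwise $\sigma_t=\widehat\sigma_j$ on $Q_z$, by Lemma \ref{l:dom}.
The law of $\widehat\sigma_j$ on $Q_z$ is within $b^2\psi(s)$ of $\mu^+$. Take
$T$ large and then $\epsilon$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:stab}-(2)]
Lift the process and its marks periodically to $\Z^2$, and take $T_0=0$. Lemmas
\ref{l:dom} and \ref{l:toom} are deterministic and still hold. The bound
\eqref{e:peierls} holds for $k=k_0:=\lfloor c_0L\rfloor$ if $c_0$ is small, since
such a walk does not detect the periodicity.

Suppose that $\sigma_t=\boxminus$ for some $t\in[T_{j-1},T_j)$. If $(z,j)$ is not
an error, then on $Q_z$ we have
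$\sigma_{T_j}=\Phi_{t,T_j}(\boxminus)\le\Phi_{T_{j-1},T_j}(\boxminus)$. By (E4)
and Lemma \ref{l:dom}, all blocks at time $j$ are therefore bad.

Now disregard all errors after time $j$. All later blocks are still bad, so Lemma
\ref{l:toom} gives a dense walk from $(0,j+L)$. It has $k\ge L$ terms, because it
reaches an error. Cover it by at most $2k/k_0$ stretches of $k_0$ consecutive
terms. One stretch contains at least $k_0/2M$ distinct errors. Up to periodicity,
its first block can be chosen in at most $L^2(j+L)$ ways. Hence
\[
\PP_\boxplus[\mathcal T_\boxminus\le e^{cL}]\le L^2(e^{cL}+L+1)\,q^{k_0}\le e^{-cL}
\]
for small $c$ and large $L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:relax}-(2)]
Let $\sigma_u=\Phi_{-t',u}(\boxplus)$. Since $\psi(t+t')\to0$ as $t'\to\infty$,
it suffices to bound $\PP[\sigma_t(0)\ne\sigma_t^+(0)]$ uniformly in $t'$. Apply
the block construction to $\sigma$, with $t$ a grid time. At a grid time
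$T_j\ge s$ we have $\sigma_{T_j}\le\sigma^+_{T_j}\le\widehat\sigma_j$, so the two
processes agree on every block that is not bad.

If they differ at $(0,t)$, they differ all along some influence path from $(0,t)$
to time $0$. This path passes through bad blocks at $J\ge t/T-2$ consecutive grid
times. By \eqref{e:speed}, outside an event of probability $e^{-t}$ it makes at
most $vt$ jumps. For large $t$, there are then at most $C_R^J$ possible sequences
of blocks.

Fix such a sequence. Take a dense walk from its latest block. Take another from
the latest block of the sequence that precedes all times visited so far, and
continue until the sequence is exhausted. These walks have $k\ge J$ terms in
total. They occupy disjoint time intervals, so they visit at least $k/M$ distinct
errors. Their lengths can be chosen in at most $2^k$ ways. Counting as in
\eqref{e:peierls}, we obtain
\[
\PP[\sigma_t(0)\ne\sigma_t^+(0)]\le e^{-t}+C_R^J\sum_{k\ge J}(2q)^k\;.
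\]
This decays exponentially once $T$ is fixed so large that $2qC_R<1$.
\end{proof}

\section{Relaxation Analysis: Proof of Proposition \ref{p:poly}}\label{s:entropy}

\subsection{Entropy dissipation}

Let $p_x^\pm$ be the Gibbs probabilities of $\sigma_x=\pm1$ given the neighbors
of $x$. For a finite set $V$ containing $x$ and its neighbors, and a measure $\nu$
with marginal $\nu_V$, put
\[
D_{x,V}(\nu)=\sum_{\sigma\in\{\pm1\}^V:\,\sigma_x=+1}
\Big(\sqrt{\nu_V(\sigma)p_x^-}-\sqrt{\nu_V(\sigma^x)p_x^+}\,\Big)^2\;.
\]
If $\nu_V=f\mu$ and $\mu$ has the Gibbs conditional law at $x$, this equals
$\mu[\Var_x\sqrt f]$, where $\Var_x$ is the variance given the other spins. By the
Cauchy--Schwarz inequality, $D_{x,V}$ increases with $V$. Let
$D(\nu)=\sup_VD_{0,V}(\nu)$.

Let $\nu_t$ be the law of $\sigma_t^+$. Let $\nu^n_t$ be its analogue on the torus
of side $n$, and $\mu^n$ the Ising measure on that torus. With $H$ the relative
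entropy, define $\mathcal S(t)=\limsup_nn^{-2}H(\nu_t^n\,|\,\mu^n)$.

\begin{lem}\label{l:diss}
For $t\le t'$, and with $V_n=[0,n)^2$,
\begin{gather}
\mathcal S(t')+c\int_t^{t'}D(\nu_u)\,du\le\mathcal S(t)\le\log2\;,\label{e:diss}\\
\mathcal S(t)\le\limsup_nn^{-2}H\big((\nu_t)_{V_n}\,|\,(\mu^+)_{V_n}\big)\;.\label{e:box}
\end{gather}
\end{lem}

\begin{proof}
Write $\nu_t^n=f\mu^n$. The inequality
$a\log(a'/a)\le(a'-a)-(\sqrt a-\sqrt{a'})^2$, the invariance of $\mu^n$ and the
bound $r_\kappa\ge\kappa e^{-4\beta}$ give
\[
\frac d{dt}H(\nu_t^n\,|\,\mu^n)\le-c\sum_x\mu^n[\Var_x\sqrt f]
\le-cn^2D_{0,V}(\nu_t^n)
\]
for every fixed $V$ and large $n$. Integrate, let $n\to\infty$, and then let
$V\uparrow\Z^2$. This proves \eqref{e:diss}, since
$\mu^n(\boxplus)\ge2^{-n^2}$.

By \eqref{e:speed}, $\nu_t^n$ and $(\nu_t)_{V_n}$ can be coupled with $O_t(n)$
expected disagreements. Their entropies and mean energies thus differ by
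$o(n^2)$. Also $\log\mu^n-\log(\mu^+)_{V_n}=O(n)$ uniformly. This proves
\eqref{e:box}.
\end{proof}

\subsection{Local comparison with the plus phase}

The following lemma is proved in Appendix \ref{a:gap}.

\begin{lem}\label{l:gap}
Let $\epsilon>0$ and let $\ell$ be large. For every
$A\subset[-\ell,\ell]\times[0,2\ell]$ and every boundary condition $\xi$ that is
plus on $\{x_2\ge1\}\setminus A$,
\[
\Var_{\mu_A^\xi}f\le e^{\epsilon\ell}\sum_{x\in A}\mu_A^\xi[\Var_xf]\;.
\]
\end{lem}

The \emph{past} of the origin is the set $\{x_2<0\}\cup\{x_2=0,\ x_1<0\}$.

\begin{lem}\label{l:local}
There exist $c_0,C$ such that the following holds for every $\epsilon>0$ and all
large $\ell$. Let $\nu$ be translation invariant and dominate $\mu^+$. Let $P$ be
a finite set which is empty, or which coincides in $B_\ell$ with the past of the
origin. Then
\[
\nu\Big[\big(\nu(\sigma_0\,|\,\sigma_P)-\mu^+(\sigma_0\,|\,\sigma_P)\big)^2\Big]
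\le e^{\epsilon\ell}D(\nu)+Ce^{-c_0\ell}\;.
\]
\end{lem}

\begin{proof}
Explore $B_\ell$ and $B_{\ell/2}$, never entering $P$. Let $\mathcal A$ and
$\mathcal A'$ be the respective sets of unrevealed sites outside $P$. For
$0\in A$, let $m_A(\xi)$ be the Gibbs mean of $\sigma_0$ in $A$, with boundary
condition $\xi$ on $P$ and plus elsewhere. It decreases with $A$. Put
\[
\mathcal G=\{\mathcal A\supset B_{\ell/2}\setminus P\}\;,\qquad
\vartheta(\xi)=\mu^+[0\notin\mathcal A'\,|\,\sigma_P=\xi]\;.
\]
On $\mathcal G$, with $\xi=\sigma_P$,
\begin{equation}\label{e:sand}
\mu^+(\sigma_0\,|\,\xi)\le m_{\mathcal A}(\xi)\le m_{B_{\ell/2}\setminus P}(\xi)
\le\mu^+(\sigma_0\,|\,\xi)+2\vartheta(\xi)\;.
\end{equation}
The last inequality follows by conditioning $\mu^+(\cdot\,|\,\xi)$ on
$\mathcal A'$. Both $\mathbf 1_{\mathcal G^c}$ and $\vartheta$ are decreasing, so
(I1) and the domination give $\nu(\mathcal G^c)+\nu(\vartheta)\le Ce^{-c_0\ell}$.

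Let $V=P\cup B_\ell$, and let $\mathcal F$ be generated by $\mathcal A$ and the
spins in $V\setminus\mathcal A$. Fix an atom of $\mathcal F$ in $\mathcal G$. Let
$f$ be the density of the conditional law of $\nu$ on $\mathcal A$ with respect to
the Gibbs measure $\mu$ defining $m_{\mathcal A}$. By Lemma \ref{l:gap}, applied
with $\epsilon/2$ and after a translation if $P=\emptyset$,
\[
\big(\nu(\sigma_0\,|\,\mathcal F)-m_{\mathcal A}\big)^2\le\|f-1\|_{L^1(\mu)}^2
\le8\Var_\mu\sqrt f\le8e^{\epsilon\ell/2}\sum_{x\in\mathcal A}\mu[\Var_x\sqrt f]\;.
\]
For fixed $x$, different atoms contribute disjoint sets of terms of
$D_{x,V}(\nu)$. So the $\nu$-average of the last sum is at most $|B_\ell|D(\nu)$.
Combine this with \eqref{e:sand}, condition on $\sigma_P$, and use Jensen's
inequality.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:poly}]
Expand the right-hand side of \eqref{e:box} by the chain rule, row by row. The
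conditional probabilities of $\mu^+$ are bounded away from $0$ and $1$. Hence each
term is bounded, and is at most a constant times the mean square difference of the
two conditional means. Lemma \ref{l:local} applies to all but $O(n\ell)$ terms and
gives
\[
\mathcal S(u)\le Ce^{\epsilon\ell}D(\nu_u)+Ce^{-c_0\ell}\;.
\]
Let $\Theta=C'e^{\epsilon\ell}$ with $C'$ large. Since $\mathcal S$ is
non-increasing, \eqref{e:diss} yields
$\mathcal S(t+\Theta)\le\frac12\mathcal S(t)+Ce^{-c_0\ell}$. Thus
$\mathcal S(\ell\Theta)\le Ce^{-c_1\ell}$, with $c_1=\min\{c_0,\log2\}$.

By \eqref{e:diss} again, $D(\nu_u)\le Ce^{-c_1\ell}$ for some $u\le\ell\Theta+1$.
Lemma \ref{l:local} with $P=\emptyset$ gives $\psi(u)^2\le Ce^{-c_1\ell/2}$ if
$\epsilon\le c_1/2$. Hence $\psi(e^{2\epsilon\ell})\le Ce^{-c_1\ell/4}$ for large
$\ell$. As $c_1$ does not depend on $\epsilon$, the proposition follows.
\end{proof}

\section{Transfer Matrix Analysis}\label{s:transfer}

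\subsection{Commuting operators}

We treat two cases together:
\[
\text{(H)}\quad n=e_2,\ u=e_1\;;\qquad\qquad
\text{(D)}\quad n=e_1+e_2,\ u=e_1-e_2\;.
\]
We work on the cylinder $\Z^2/(Lu\Z)$. The \emph{level} of a site $x$ is
$n\cdot x$. Each level is a ring of $L$ sites, indexed by $j=x_1\bmod L$.

Let $\xi$ be the configuration on a level and $\eta$ that on the level below it.
The transfer matrix $\TT(\xi,\eta)$ is the weight of all bonds going north or east
from the lower level. We define it, together with functions $\phi_j$ and $U$, by
\[
\begin{array}{llll}
\text{(H)}&\TT(\xi,\eta)=e^{\beta\sum_j\eta_j(\xi_j+\eta_{j+1})}\;,
&\phi_j(\eta)=e^{-2\beta\eta_{j-1}\eta_j}\;,
&U(\eta)=\ch\sh\sum_j\eta_j\eta_{j+1}\;,\\[3pt]
\text{(D)}&\TT(\xi,\eta)=e^{\beta\sum_j\eta_j(\xi_j+\xi_{j+1})}\;,
&\phi_j(\eta)=1\;,
&U(\eta)=\sh^2\sum_j\eta_j\eta_{j+1}\;.
\end{array}
\]
Define an operator on functions of one level by
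\[
(\HH f)(\eta)=\sum_j\phi_j(\eta)f(\eta^j)+U(\eta)f(\eta)\;.
\]
Let $r_j^\dir$ be the directed rate at site $j$ of the lower level, and $r_j^*$
the adjoint rate at site $j$ of the upper level. Both are functions of
$(\xi,\eta)$. From the definitions and \eqref{e:expand},
\begin{gather}
\TT(\xi,\eta^j)=r_j^\dir\phi_j(\eta)\TT(\xi,\eta)\;,\qquad
\phi_j(\xi)\TT(\xi^j,\eta)=r_j^*\,\TT(\xi,\eta)\;,\label{e:flip}\\
\sum_jr_j^*-\sum_jr_j^\dir=U(\eta)-U(\xi)\;.\label{e:tele}
\end{gather}
Since $\phi_j(\eta^j)\phi_j(\eta)=1$, it follows that
\[
(\HH\TT)(\xi,\eta)=\TT(\xi,\eta)\Big[\sum_jr_j^*+U(\xi)\Big]
=\TT(\xi,\eta)\Big[\sum_jr_j^\dir+U(\eta)\Big]=(\TT\HH)(\xi,\eta)\;.
\]

The next lemma follows from the free-fermion solution; see Appendix
\ref{a:spec}. We call a function even or odd according to its parity under the
global spin flip.

\begin{lem}\label{l:spec}
For large $L$, the matrix $\TT$ has simple eigenvalues $\Lambda_0>\Lambda_1>0$,
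with an even and an odd eigenvector respectively. Their spectral projections
satisfy $\HH P_i=P_i\HH=E_iP_i$ and $P_i(\boxplus,\boxplus)>0$. With
$\Delta=\log(\Lambda_0/\Lambda_1)$ and $\lambda=E_0-E_1$,
\begin{gather}
\|\TT^k(1-P_0-P_1)\|\le\Lambda_0^k\,e^{CL-ck}\;,\label{e:rest}\\
\Delta=e^{-L\tau(u)+o(L)}\;,\qquad
\lim_{L\to\infty}\frac{\kappa\lambda}{\Delta}=-w(n)\;.\label{e:ratio}
\end{gather}
\end{lem}

The entries of $\TT$ lie in $[e^{-2\beta L},e^{2\beta L}]$. Hence all entries of
$\TT^k/\Lambda_0^k$, $k\ge1$, and of $P_0$ lie in $[e^{-CL},e^{CL}]$. An error as
in \eqref{e:rest} is therefore also small relative to these entries.

\subsection{Traveling wave}

Let $K=L^3$. Let $\pi$ be the Ising measure on the cylinder with plus spins on the
levels $\le-K$ and minus spins on the levels $\ge K$.

\begin{prop}\label{p:wave}
Let $d=O(L)$ be a positive integer and $t=d\Delta/(\kappa\lambda)$. Start the
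driven dynamics from $\pi$. On the levels in $[-K/2,K/2]$, its law at time $t$ is
within total variation distance $e^{-L^2}$ of $\pi$ translated by $-de_2$.
\end{prop}

\begin{proof}
Consider the levels from $-K$ to $K'=K-d-1$, and weights of the form
\[
\mathcal W_{\mathsf a,\mathsf b}
=\mathsf a(\xi^{K'})\prod_{y=-K}^{K'-1}\TT(\xi^{y+1},\xi^y)\;\mathsf b(\xi^{-K})\;,
\qquad\mathsf a>0\;,\ \mathsf b\ge0\;.
\]
Let the spins below the top level flip at the rates $r^\dir$. Let spin $j$ of the
top level $\xi$ flip at rate $\phi_j(\xi^j)\mathsf a(\xi^j)/\mathsf a(\xi)$.

We compute the forward equation, dividing all flows by
$\mathcal W_{\mathsf a,\mathsf b}$; by linearity we may assume $\mathsf b>0$. By
\eqref{e:flip}, the inflow through a site above the bottom level is $r^*$, and
this includes the top level. The inflow through site $j$ of the bottom level
$\eta$ is $\phi_j(\eta)\mathsf b(\eta^j)/\mathsf b(\eta)$. Subtracting the
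outflows and telescoping with \eqref{e:tele}, we are left with
$\HH\mathsf b/\mathsf b-\HH^\top\mathsf a/\mathsf a$. So the generator sends
$\mathcal W_{\mathsf a,\mathsf b}$ to
\[
\mathcal W_{\mathsf a,\HH\mathsf b}-\mathcal W_{\HH^\top\mathsf a,\mathsf b}\;.
\]
Multiply these rates by $\kappa$, and add the rates $r^\rev$ on all levels except
the two extreme ones. The latter preserve $\mathcal W_{\mathsf a,\mathsf b}$ by
detailed balance. Thus, for $0\le s\le t$, the weight
$\mathcal W_{\mathsf a_s,\mathsf b_s}$ with
\[
\mathsf a_s=e^{\kappa(t-s)\HH^\top}\TT^\top\delta_\boxminus\;,\qquad
\mathsf b_s=e^{\kappa s\HH}\delta_\boxplus
\]
is proportional to the law at time $s$ of a time-inhomogeneous Markov chain. This
chain follows the driven dynamics except on its two extreme levels.

We have $\kappa\lambda t=d\Delta$ and $\|e^{\kappa t\HH}\|\le e^{CL^2}$. For
$k\ge K/5$, \eqref{e:rest} shows that
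\[
\TT^ke^{\kappa t\HH}\;\propto\;P_0+e^{-\Delta(k+d)}P_1+O(e^{-cK})
\;\propto\;\TT^{k+d}\big(1+O(e^{-cK})\big)\qquad\text{entrywise}\;.
\]
In other words, seen from the levels in $[-3K/4,3K/4]$, the factor
$e^{\kappa t\HH}$ acts as $d$ additional levels. At time $0$ they are at the top,
and the law is that of $\pi$. At time $t$ they are at the bottom, and the law is
that of the translate of $\pi$. Both statements hold up to $O(e^{-cK})$. By
\eqref{e:speed}, the chain and the driven dynamics can be coupled to agree on
$[-K/2,K/2]$ at time $t$, up to an error of the same order.
\end{proof}

\subsection{Magnetization profile}

Let $\pi^+$ be defined like $\pi$, but with plus spins at both ends. Let $M(y)$
and $M^+(y)$ be the mean spin on level $y$ under $\pi$ and $\pi^+$. Define
\[
g(k)=\frac{\TT^k(\boxplus,\boxplus)-\TT^k(\boxminus,\boxplus)}
{\TT^k(\boxplus,\boxplus)+\TT^k(\boxminus,\boxplus)}\;,\qquad g=g(2K)\;,\qquad
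\rho=\frac\Delta{1-g}\;.
\]

\begin{lem}\label{l:profile}
We have $1-g\asymp\Delta K$, so that $\rho\asymp1/K$. For $|y|\le K/2$,
\[
M(y-1)-M(y+1)=(4+o(1))\rho\,M^+(y)+O(e^{-cK})\;.
\]
\end{lem}

\begin{proof}
By Lemma \ref{l:spec}, $g(k)=\vartheta e^{-\Delta k}+O(e^{CL-ck})$ for some
$\vartheta=\vartheta(L)>0$. Now $g(k)$ is the correlation between two levels at
distance $k$, each collapsed to a single spin. Collapsing the middle level as well
increases this correlation, by Griffiths' inequality, so $g(2k)\le g(k)^2$.
Letting $k\to\infty$ gives $\vartheta\ge1$. Together with $g(K)\le1$, this gives
$e^{-2\Delta K}\le g\le e^{-\Delta K}$ up to $O(e^{-cK})$. The first claim
follows, since $\Delta K\to0$.

Multiplication by a spin changes parity, so only the terms pairing $P_0$ with
$P_1$ contribute to the mean spin. Hence there are constants $A_1,A_2$ such that,
up to $O(e^{-cK})$,
\[
(1-g)M(y)=A_1e^{-\Delta y}-A_2e^{\Delta y}\;,\qquad
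(1+g)M^+(y)=A_1e^{-\Delta y}+A_2e^{\Delta y}\;.
\]
Thus $M(y-1)-M(y+1)=2\sinh\Delta\cdot\frac{1+g}{1-g}M^+(y)+O(e^{-cK})$.
\end{proof}

\section{Interface Velocity: Proof of Theorem \ref{t:vel}}\label{s:velocity}

Reflection in the main diagonal preserves our class of dynamics, so it suffices to
treat the cases (H) and (D). Fix a large $A\ge10v$ and a small $\delta>0$, and set
\[
L=\lceil At\rceil\;,\qquad\ell=\lceil\delta t\rceil\;,\qquad V=\lceil vt\rceil\;.
\]
All processes in this section live on the cylinder. A quantity is
\emph{negligible} if it is $O(t^{-k})$ for every $k$. An event holds
\emph{with overwhelming probability} (w.o.p.) if its complement has negligible
probability. Polynomially many such events can be intersected. The constants in
$O(\ell)$ do not depend on $\delta$, once $t$ is large.

\subsection{Geometry of the interface}

A site $x$ is \emph{plus-screened} if the exploration of $x+B_{2\ell}$ leaves
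$x+B_\ell$ unrevealed. This event depends only on the spins outside $x+B_\ell$.
\emph{Minus-screened} sites are defined symmetrically.

\begin{lem}\label{l:thin}
Under $\pi^+$, w.o.p.\ every site is plus-screened between the levels $-K$ and
$K$. Under $\pi$, there is a random level $Y$ such that, w.o.p., every site with
level in $[-K,Y-6\ell]$ is plus-screened and every site with level in
$[Y+6\ell,K]$ is minus-screened.
\end{lem}

\begin{proof}
Allow the top boundary to be either all plus or all minus. The disagreement edges
then form an even subgraph of a dual graph $G$, with weight $e^{-2\beta|\cdot|}$.
Split it into non-crossing closed contours by a fixed rule for rounding corners.
The measures $\pi^+$ and $\pi$ arise by conditioning on an even or odd number of
non-contractible contours. These events have probability $(1\pm g)/2$.

Follow a contour, and cut it each time it leaves the box of radius $\sqrt L$ around
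the previous cut point. The cut points $z_i$ form its skeleton, and we call
$\sum_i\tau(z_{i+1}-z_i)$ its length. By the random-line representation
\cite{PV1,PV2}, distinct contours with prescribed skeletons are present with
probability at most $\prod_iCe^{-\tau(z_{i+1}-z_i)}$.

We recall why this bound holds on the cylinder. The probability of a family of
contours is the product, over its successive pieces $\gamma$, of
$e^{-2\beta|\gamma|}Z(G'\setminus\bar\gamma)/Z(G')$. Here $Z$ is the partition
function of even subgraphs, $\bar\gamma$ is the set of edges inspected in tracing
$\gamma$, and $G'$ is $G$ without the edges inspected earlier. By Griffiths'
inequality, this factor increases when $G'$ is intersected with a box containing
$\bar\gamma$. The box is planar, and the sum over $\gamma$ is at most a constant
times a dual two-point function. So (I2) applies.

Each piece has $O(L)$ possible endpoints, and each piece but the last of a contour
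has length at least $c\sqrt L$. Hence, for $a\ge c\ell$, the probability that one
or two contours have total length at least $a$ is at most $e^{-a+o(a)}$. Now:
\begin{itemize}
\item a contour of diameter at least $\ell/2$ has length at least $c\ell$;
\item a non-contractible contour has length at least $L\tau(u)$;
\item if it also spans more than $\ell$ levels, its length is at least
$L\tau(u)+c_\delta L$, by strict convexity.
\end{itemize}
By \eqref{e:ratio} and Lemma \ref{l:profile}, $1-g=e^{-L\tau(u)+o(L)}$. It follows
that, under $\pi$, w.o.p.\ exactly one contour has diameter at least $\ell/2$, and
it is non-contractible and spans at most $\ell$ levels. Let $Y$ be a level that it
meets. Minus clusters below it and plus clusters above it are enclosed by small
contours, which gives the claim. Under $\pi^+$, w.o.p.\ all contours are small.
\end{proof}

\begin{lem}\label{l:uniform}
Let $F(y)=\pi(Y>y)$. Uniformly for $|y|\le10V$,
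\[
F(y)=F(0)-\rho y+O(\rho\ell)\;.
\]
\end{lem}

\begin{proof}
By (I1), the mean of $\sigma_x$ given the spins outside $x+B_\ell$ lies in
$[-m,m]$ up to a negligible error. Its mean given that $x$ is plus-screened is at
least $m$. So Lemma \ref{l:thin} gives, up to negligible errors, $M^+(y)=m$ and
\[
m\big(2F(y+6\ell)-1\big)\le M(y)\le m\big(2F(y-6\ell)-1\big)\;.
\]
By Lemma \ref{l:profile}, $M(y)=M(0)-2m\rho y+o(\rho L)$ for even $y=O(L)$. The
claim follows, since $F$ is monotone and $\rho\asymp L^{-3}$.
\end{proof}

The next lemma turns screening into exact agreement.

\begin{lem}\label{l:clean}
Suppose that the initial law satisfies the DLR equations in $x+B_{2\ell}$, and
let $s\in[\ell/2v,\ell/v]$. Then w.o.p., if $x$ is initially plus-screened, we
have $\sigma_s(x)=\sigma_s^+(x)$. The same holds with minus signs.
\end{lem}

\begin{proof}
Given that $x$ is plus-screened, the initial law on $x+B_\ell$ dominates $\mu^+$.
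By \eqref{e:speed} and the invariance of $\mu^+$, the conditional mean of
$\sigma_s(x)$ is at least $m-2e^{-\ell}$. The mean of $\sigma_s^+(x)$ is at most
$m+\psi(s)+2e^{-\ell}$. Since $\sigma_s\le\sigma_s^+$, Proposition \ref{p:poly}
concludes the proof.
\end{proof}

\subsection{Flat initial configurations}

Let $\zeta^y$ be the process started from the configuration that is plus exactly
on the levels $\le y$. Define the displacements of its two fronts by
\begin{align*}
I_y&=\max\{j:\zeta_t^y=\sigma_t^+\text{ on all levels}\le y+j\}\;,\\
J_y&=\min\{j:\zeta_t^y=\sigma_t^-\text{ on all levels}>y+j\}\;,
\end{align*}
both truncated to $[-2V,2V]$. Their joint law does not depend on $y$; write
$I=I_0$ and $J=J_0$. By \eqref{e:speed} and \eqref{e:differ}, w.o.p.,
\begin{equation}\label{e:fronts}
I_y\ge-V\;,\qquad J_y\le V\;,\qquad I_y\le J_y+O(\ell)\;.
\end{equation}

\begin{lem}\label{l:mean}
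We have $\EE I\ge w(n)t-O(\ell)$ and $\EE J\le w(n)t+O(\ell)$.
\end{lem}

\begin{proof}
Choose an integer $d$ such that $t'=d\Delta/(\kappa\lambda)$ satisfies
$s:=t-t'\in[\ell/2v,\ell/v]$. By \eqref{e:ratio}, $d=-w(n)t+O(\ell)$. Start
$\sigma$ from $\pi$, independently of the marks, and let $Y$ be its initial
interface level.

We first compare $\sigma$ with flat configurations. Let $|y|\le2V$ and
$y\ge Y+8\ell$. By Lemmas \ref{l:thin} and \ref{l:clean}, w.o.p.\
$\sigma_s=\sigma_s^-$ on the levels in $[y-2\ell,K/2]$. By \eqref{e:speed},
w.o.p.\ $\zeta_s^y=\sigma_s^+$ on the levels $\le y-\ell$. So
$\sigma_s\le\zeta_s^y$ on the levels $\le K/2$, and hence w.o.p.\
\begin{equation}\label{e:below}
\sigma_t\le\zeta_t^y\qquad\text{on the levels}\le0\;.
\end{equation}

Let $\mathcal E$ be the event that $\sigma_t=\sigma_t^+$ on the levels in
$[-4V,0]$. Apply Proposition \ref{p:wave} at time $t'$, and then Lemmas
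\ref{l:thin} and \ref{l:clean} on $[t',t]$. Since
$\sigma_t\le\sigma_t^+\le\Phi_{t',t}(\boxplus)$, we get
$\PP[\mathcal E]\ge F(d+6\ell)$ up to a negligible error.

Put $y=\max\{Y+8\ell,-2V\}$. We claim that $y+I_y\ge0$ w.o.p.\ on $\mathcal E$.
This is trivial if $y\ge2V$. Otherwise, \eqref{e:below} gives
$\zeta^y_t=\sigma_t^+$ on the levels in $[-4V,0]$, and \eqref{e:speed} gives the
same on all lower levels. This proves the claim. By \eqref{e:fronts}, w.o.p.\
$I_{-2V}<2V$, so in fact $y=Y+8\ell$. As the marks are independent of $Y$,
\[
F(d+6\ell)\le\PP[Y+8\ell+I_{Y+8\ell}\ge0]=\EE\,F(-I-8\ell-1)
\]
up to a negligible error. Lemma \ref{l:uniform} turns this into
$-\rho d\le\rho\,\EE I+O(\rho\ell)$, which is the first bound.

For the second, exchange the two signs and the two directions along the cylinder.
The event that $\sigma_t=\sigma_t^-$ on the levels in $[0,4V]$ has probability at
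least $1-F(d-6\ell)$, and on it $Y-8\ell+J_{Y-8\ell}<0$, both up to negligible
errors. Lemma \ref{l:uniform} then gives $\EE J\le-d+O(\ell)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:vel}]
Define $I'$ like $I$, but require agreement only on the columns $0\le x_1\le t$.
Define $I''$ in the same way on these columns shifted by $\lfloor L/2\rfloor$. The
two variables have the same law. By \eqref{e:speed}, w.o.p.\ they coincide with
functions of disjoint sets of marks. By \eqref{e:differ}, w.o.p.\ both lie in
$[I,J+O(\ell)]$.

By Lemma \ref{l:mean}, this interval has expected length $O(\ell)$, and
$\EE I'=w(n)t+O(\ell)$. Hence $\EE|I'-I''|=O(\ell)$, and independence gives
$\EE|I'-\EE I'|=O(\ell)$. Therefore
\[
\EE|I-w(n)t|+\EE|J-w(n)t|=O(\ell)\;.
\]
Since $I$ and $J$ do not depend on $\delta$, both $I/t$ and $J/t$ converge to
$w(n)$ in probability. By \eqref{e:speed}, the processes on the cylinder and on
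$\Z^2$ can be coupled to agree on $B_{At/10}$ with probability tending to $1$. As
$A$ is arbitrarily large, the theorem follows.
\end{proof}

\appendix

\section{Proof of Lemma \ref{l:toom}}\label{a:toom}

We follow the version of Toom's proof \cite{To} given by Berman and Simon
\cite{BS} and G\'acs \cite{Ga}.

For each bad block $u=(z,j)$ that is not an error, choose bad blocks
$u^i\in(z+N_i)\times\{j-1\}$, its \emph{targets}. Fix a bad block $u_0$, and keep
only the finitely many blocks reachable from it through targets. Let
$\mathcal E(u)\ne\emptyset$ be the set of errors reachable from $u$.

Call two blocks with the same time adjacent if their sets $\mathcal E$ intersect,
and call the connected components \emph{clusters}. Distinct clusters with the same
time reach disjoint sets of errors, and an error is a cluster by itself. For three
blocks $u_i=(z_i,j)$, put $\operatorname{sp}(u_1,u_2,u_3)=\sum_in_i\cdot z_i$.
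This \emph{span} is $0$ if the blocks coincide. It is at most $6R$ if they are
within distance $2R$ of each other.

\smallskip
\noindent\textbf{Claim.} Let $u_1,u_2,u_3$ lie in a cluster $\mathcal K$ at time
$j$. Then they lie in a connected graph, at times $\le j$, whose edges are
admissible steps of a walk, which contains $f\ge1$ errors reachable from
$\mathcal K$, and which has at most $3N+f-1$ edges, where
\[
N+\operatorname{sp}(u_1,u_2,u_3)\le6R(f-1)\;.
\]

We argue by induction on $j$. If $\mathcal K$ is an error, take $f=1$ and $N=0$.
Otherwise consider the clusters at time $j-1$ that contain a target of a block of
$\mathcal K$. Every block of such a cluster is a target of a block of
$\mathcal K$, so these clusters reach only errors reachable from $\mathcal K$.
Join two of them by a \emph{fork} if they contain two targets of one block. The
resulting graph is connected, because adjacent blocks of $\mathcal K$ have targets
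in a common cluster.

Take a minimal subtree connecting the clusters $\mathcal K_i\ni u_i^i$,
$i=1,2,3$. Assign three \emph{poles} to each of its clusters and forks, as
follows. The $i$-th pole of $\mathcal K_i$ is $u_i^i$. The $i$-th pole of any
other cluster is its block on the fork leading toward $\mathcal K_i$. The $i$-th
pole of a fork is its endpoint on the side of $\mathcal K_i$.

Consider a cluster and an incident fork, meeting at a block with position $z$. For
each $i$, either the fork leads from the cluster toward $\mathcal K_i$ and makes
this block the $i$-th pole of the cluster, or the block is the $i$-th pole of the
fork. So this incidence contributes $\sum_in_i\cdot z=0$ to the total span. Hence
the spans of all clusters and forks of the subtree add up to
\[
\operatorname{sp}(u_1^1,u_2^2,u_3^3)\ge\operatorname{sp}(u_1,u_2,u_3)+1\;,
\]
where we used \eqref{e:gain}.

Apply the induction hypothesis to each of the $k$ clusters with its poles. Add the
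$k-1$ forks and the three edges $\{u_i,u_i^i\}$. By minimality, each endpoint of a
fork is a pole of its cluster, so the graph is connected. Put
$f=\sum f_{\mathcal K'}$ and $N=1+\sum N_{\mathcal K'}$. There are at most
$3N+f-1$ edges, and
\[
N+\operatorname{sp}(u_1,u_2,u_3)\le6R\sum(f_{\mathcal K'}-1)+6R(k-1)=6R(f-1)\;.
\]
This proves the claim.

Taking $u_1=u_2=u_3=u_0$, we get a connected graph with $f$ errors and at most
$(18R+1)(f-1)$ edges. A walk from $u_0$ around a spanning tree has at most $Mf$
terms, so it is dense. \qed

\section{Proof of Lemma \ref{l:gap}}\label{a:gap}

This is an adaptation of the block argument of Martinelli \cite{Ma}. Let
$b=\lceil\delta\ell\rceil$, $A_i=A\cap\{x_2\ge ib\}$ and
$S_i=A_i\setminus A_{i+2}$. Fix the spins outside $A_i$.

The boundary condition of $A_{i+1}$ is plus except on the row below it. By
monotonicity and (I3), with probability $1-o(1)$ no minus path joins that row to a
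neighbor of $A_{i+2}$, whatever the spins on that row. Exploring the minus
clusters of that row under the monotone coupling, we see that the law on $A_{i+2}$
is within $o(1)$ of the law for the all-plus boundary condition.

Thus, resampling $A_{i+1}$ and then $S_i$ couples any two configurations on $A_i$
with probability at least $1/2$. The product of the two conditional expectations
therefore has norm at most $2^{-1/2}$ on centered functions, and
\[
\Var_{A_i}f\le4\,\mu_{A_i}\big[\Var_{A_{i+1}}f+\Var_{S_i}f\big]\;.
\]
Iterate this at most $2/\delta+1$ times. Each $S_i$ lies in a strip of height
$2b$. By the canonical path bound \cite{Ma}, in which spins are updated column by
column, its Poincar\'e constant is at most $C\ell^2e^{Cb}$ for any boundary
condition. The total constant is at most $C_\delta\ell^2e^{C\delta\ell}$. Take
$\delta$ small. \qed

\section{Proof of Lemma \ref{l:spec}}\label{a:spec}

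\subsubsection*{Common eigenvectors}
Use the basis of monomials $\prod_{j\in A}\eta_j$. In this basis $\TT$ has
non-negative entries, as one sees by expanding the exponential. The off-diagonal
entries of $\HH$ join $A$ to $A\triangle\{j-1,j\}$. They equal $\sh(\ch\pm1)$ in
case (H) and $\sh^2$ in case (D), so they are positive, and $\HH$ is irreducible
in each parity sector.

By the Perron--Frobenius theorem, the eigenvalue of $\HH$ with the largest real
part in each sector, $E_0$ or $E_1$, is simple. Its left and right eigenvectors
have positive coefficients. These are also eigenvectors of $\TT$, and being
positive they belong to its spectral radius $\Lambda_0$ or $\Lambda_1$ in that
sector. The value of a function at $\boxplus$ is the sum of its coefficients, so
$P_i(\boxplus,\boxplus)>0$.

\subsubsection*{Spectrum of $\TT$}
Let $\mathcal P_0=\frac{2\pi}L(\Z+\frac12)$ and $\mathcal P_1=\frac{2\pi}L\Z$,
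modulo $2\pi$, and define $\omega(p)>0$ by
\[
\text{(H)}\quad\omega^2=(\ch^2/\sh-\cos p)^2-1\;,\qquad\qquad
\text{(D)}\quad\omega^2=1+\sh^4-2\sh^2\cos p\;.
\]
In case (H), $\TT$ is conjugate to a symmetric matrix by a diagonal matrix with
entries $e^{O(L)}$. In case (D) it is normal, since $\TT^\top$ is $\TT$ composed
with a rotation of the ring. By \cite{Ka} and \cite[Chapter 7]{Ba}, the moduli of
its eigenvalues in the even ($i=0$) and odd ($i=1$) sectors are
\[
\text{(H)}\quad\prod_{p\in\mathcal P_i}
\big(2\sh\,e^{\pm\operatorname{arsinh}\omega(p)}\big)^{1/2}\;,\qquad\qquad
\text{(D)}\quad\prod_{p\in\mathcal P_i}\big(2(\ch^2\pm\omega(p))\big)^{1/2}\;.
\]
For $\sh>1$, the choice of all plus signs occurs exactly once in each sector. Since
$\omega$ is bounded away from $0$, this proves simplicity and \eqref{e:rest}.

\subsubsection*{Spectrum of $\HH$}
Let $X_j$ flip spin $j$ and let $Z_j$ multiply by it. The Jordan--Wigner
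transformation \cite{LSM} gives Majorana operators with $X_j=ia_jb_j$ and
$Z_jZ_{j+1}=ib_ja_{j+1}$. They are antiperiodic in the even sector and periodic in
the odd one. In these variables,
\[
\text{(H)}\quad\HH=\sum_j\big(i\ch\,a_jb_j+i\ch\sh\,b_ja_{j+1}+\sh\,b_{j-1}b_j\big)\;,
\qquad
\text{(D)}\quad\HH=\sum_j\big(ia_jb_j+i\sh^2b_ja_{j+1}\big)\;.
\]
On the Fourier modes of $(a,b)$ with momentum $p$, the commutator with $\HH$ acts
by
\[
\text{(H)}\ \begin{pmatrix}0&-2i\ch(1-\sh e^{-ip})\\
2i\ch(1-\sh e^{ip})&-4i\sh\sin p\end{pmatrix},\qquad
\text{(D)}\ \begin{pmatrix}0&-2i(1-\sh^2e^{-ip})\\
2i(1-\sh^2e^{ip})&0\end{pmatrix}.
\]
The eigenvalues are $\pm2\sh\,\omega(p)-2i\sh\sin p$ and $\pm2\omega(p)$,
respectively. The eigenvalues of $\HH$ are signed half-sums of those with positive
real part.

The choice of all plus signs has the right parity in both sectors. Indeed,
multiply the terms of $\HH$ containing an $X_j$ by a parameter in $[0,1]$. As
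$\sh>1$, no real part vanishes along this deformation. At parameter $0$, the top
eigenspace is spanned by $\delta_\boxplus\pm\delta_\boxminus$, one vector of each
parity.

Write $\sum^\pm=\sum_{p\in\mathcal P_0}-\sum_{p\in\mathcal P_1}$. We have shown
that
\[
\begin{array}{lll}
\text{(H)}&\lambda=\sum^\pm\sh\,\omega\;,
&\Delta=\sum^\pm\tfrac12\operatorname{arsinh}\omega\;,\\[3pt]
\text{(D)}&\lambda=\sum^\pm\omega\;,
&\Delta=\sum^\pm\tfrac12\log(\ch^2+\omega)\;.
\end{array}
\]

\subsubsection*{Asymptotics}
For a smooth even function $f$ with Fourier coefficients $\widehat f$, we have
$\sum^\pm f=-4L\sum_{j\ge1\text{ odd}}\widehat f(jL)$. Each of the four summands
above has the form $G(\omega)$, with $G$ analytic at $0$ and $G'(0)>0$. In the
variable $z=e^{ip}$, it extends analytically to the punctured unit disc slit along
$(0,z_0]$. Here $z_0$ is a simple zero of $\omega^2$, and $z_0=e^{-\tau(u)}$ by
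(I2).

Shrink the contour defining $\widehat f(L)$ onto the slit. Near $z_0$, the jump of
$G(\omega)$ across the slit is $G'(0)(1+O(z_0-z))$ times that of $\omega$. Hence
\[
\sum\nolimits^\pm G(\omega)=(G'(0)+o(1))\sum\nolimits^\pm\omega\;,\qquad
\sum\nolimits^\pm\omega\asymp L^{-1/2}z_0^L\;.
\]
So $\Delta=e^{-L\tau(u)+o(L)}$, and $\lambda/\Delta$ tends to $2\sh$ in case (H)
and to $2\ch^2$ in case (D). This is \eqref{e:ratio}. \qed

\end{document}
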